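\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}

\title[Rigidity for the energy-critical NLW in high dimensions]{Rigidity of compact solutions of the focusing energy-critical wave equation in dimensions six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

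\begin{abstract}
We study the equation $u_{tt}-\Delta u=|u|^{4/(N-2)}u$ in space dimensions $N\geq6$. We prove that a non-zero solution whose orbit is precompact in the energy space, modulo translations and dilations, is a Lorentz transform of a stationary solution. This establishes the rigidity conjecture of Duyckaerts, Kenig, and Merle in all these dimensions, odd and even. No symmetry, size, or nondegeneracy assumption is made.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of the focusing energy-critical wave equation in $N\geq 6$ space dimensions:
\begin{equation}\label{nlw}
u_{tt}-\Delta u=F(u):=|u|^{p-1}u,\qquad p=\tfrac{N+2}{N-2}.
\end{equation}
Put $d=\frac{N-2}2$. The dilations $u\mapsto\lambda^du(\lambda t,\lambda x)$ map solutions to solutions. They preserve the norm of $u[t]=(u(t),u_t(t))$ in $\cH=\dot H^1\times L^2$, as well as the conserved energy and momentum
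\[
E=\int\tfrac12u_t^2+\tfrac12|\nabla u|^2-\tfrac1{p+1}|u|^{p+1}\,dx,\qquad P=-\int u_t\nabla u\,dx.
\]

\begin{definition}[Solution]
Let $q=\frac{2(N+1)}{N-2}$. A \emph{solution} on an interval $I$ is a function with $u[\cdot]\in C(I;\cH)$ and $u\in L^q_{\rm loc}(I;L^q(\R^N))$ that satisfies \eqref{nlw} in Duhamel form. Solutions are always taken on their maximal interval, which we call the \emph{lifespan}.
\end{definition}

\begin{definition}[Compactness property]\label{D:compact}
A solution has the \emph{compactness property} if there are $\lambda(t)>0$ and $x(t)\in\R^N$ such that the pairs
\begin{equation}\label{orbit}
\bigl(\lambda(t)^d\,u(t,x(t)+\lambda(t)\,\cdot\,),\ \lambda(t)^{d+1}u_t(t,x(t)+\lambda(t)\,\cdot\,)\bigr),
\end{equation}
with $t$ ranging over the whole lifespan, form a precompact subset of $\cH$.
\end{definition}

\begin{definition}[Solitary wave]
A \emph{solitary wave} is a function
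\[
Q\bigl((\mathrm{Id}-\ell\otimes\ell)^{-1/2}(x-\ell t)\bigr),
\]
where $|\ell|<1$ and $Q\in\dot H^1\setminus\{0\}$ solves $-\Delta Q=F(Q)$.
\end{definition}

Solitary waves have the compactness property. We prove the converse.

\begin{theorem}[Rigidity]\label{T:main}
Let $N\geq6$. Every non-zero solution of \eqref{nlw} with the compactness property is a solitary wave. Its velocity is $\ell=P/E$.
\end{theorem}

If a solution returns once to a similar copy of an earlier state, then its whole orbit is generated by a compact arc. Hence we obtain

\begin{corollary}[No recurrence]
Let $N\geq6$ and let $u$ be a non-zero solution. Suppose that for some $t_1\neq t_0$ the state $u[t_1]$ is obtained from $u[t_0]$ by a translation, an orthogonal transformation, and a dilation. Then $u$ is a solitary wave.
\end{corollary}

Solutions with the compactness property are the objects produced by the concentration-compactness method of Kenig and Merle \cite{KM}. Duyckaerts, Kenig, and Merle \cite{DKM15,DKM16} conjectured that the non-zero ones are solitary waves, and identified their classification as a step toward soliton resolution without symmetry. They worked in dimensions $3$, $4$, and $5$. There they settled the radial case \cite{DKM11}, proved convergence to a solitary wave along a sequence of times \cite{DKM15}, and proved the conjecture when the limiting stationary state is nondegenerate \cite{DKM16}. They remark that the restriction on the dimension serves only to avoid a rough nonlinearity.

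For $N\geq6$, the dynamics up to the energy of the ground state are studied in \cite{BCLPZ,LZ}, and radial soliton resolution is proved in \cite{DKM23,CDKM6,JL}. We know of no earlier classification of large non-radial compact solutions in these dimensions. Our proof uses $p\leq2$, and we make no claim for $N\leq5$.

There are two main obstacles. The first is that stationary solutions exist with arbitrarily large energy \cite{Ding} and are not classified. They are not known to be nondegenerate, so modulation theory is unavailable. Moreover, Chen, Holmer, and Shen \cite{CHS} have shown in dimension five that a radiating solution can drift forever among stationary states of different shapes.

The second obstacle is specific to even dimensions. There the exterior energy inequality fails \cite{CKS}, and there are non-radiating free waves that are invariant under the critical scaling. An example for $N=6$ is $t^2|x|^{-4}-\frac12|x|^{-2}$. Collot, Duyckaerts, Kenig, and Merle \cite{CDKM} analyze this \emph{resonance} in the radial setting. It fails to have finite energy only logarithmically, so a slowly damped multiple of it could be the far field of a compact solution.

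\subsection{Outline of the proof}

We never linearize around a stationary state. Our main tool is the monotonicity formula in self-similar variables, which goes back to Antonini and Merle \cite{AM} and was applied to the energy-critical equation in \cite{KM,DJKM}.

In Section~\ref{S:global} we show that a compact solution is global and concentrates along a timelike line. After a Lorentz transformation, this line is the time axis. Let $h_s$ be the scale-invariant $H^1$ norm of $u$ on the spacetime region at distance about $2^s$ from both the origin and the axis; see \eqref{norms}. Set
\begin{equation}\label{kappa}
\kappa_*=\liminf_{s\to\infty}\,\bigl(-s^{-1}\log_2h_s\bigr)\in[0,\infty].
\end{equation}
We distinguish three scenarios:
\begin{itemize}
\item[I.] (Rapid decay) $\kappa_*>\frac12$.
\item[II.] (Resonance) $\kappa_*=0$.
\item[III.] (Slow decay) $0<\kappa_*\leq\frac12$.
\end{itemize}

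In Scenario I we send the vertex of the monotonicity formula to the distant past, and then to the distant future. The two resulting inequalities add up to $\int u_t^2\leq0$. This is done in Section~\ref{S:rapid}.

The other scenarios require a description of the far field. Section~\ref{S:axis} shows that the solution near the axis is controlled by the solution away from it. This rests on Scenario I and on the fact that stationary solutions vanish only to finite order at infinity. Section~\ref{S:limits} shows that normalized limits at large scales are non-radiating free waves.

In Scenario II these limits are self-similar, and so the error in the localized monotonicity formula is negligible. The energy of the far field enters that formula with the same sign as the dissipation. In Section~\ref{S:res} we deduce a power rate of decay, which is a contradiction.

In Scenario III the dissipation forces the core to shrink so quickly that it cannot generate its own far field. This is the subject of Section~\ref{S:slow}.

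\section{Notation and useful lemmas}

We write $z=(t,x)$, $r=|x|$, and $\Box=\partial_t^2-\Delta$. The \emph{axis} is the line $\{r=0\}$. The lengths $|z|$ and $|\partial u|$ are Euclidean, and $\jb z=(1+|z|^2)^{1/2}$. Indices are raised, and dot products of spacetime vectors are taken, with the metric $g=\mathrm{diag}(-1,1,\dots,1)$. We fix a smooth non-increasing $\theta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\theta_R(z)=\theta(|z|/R)$.

Let $Z=t\partial_t+x\cdot\nabla$ and $S=Z+d$. We write $\Gamma u$ for the list consisting of $Zu$, the rotations $(x_i\partial_j-x_j\partial_i)u$, and the boosts $(t\partial_i+x_i\partial_t)u$. Then $|\Gamma u|\lesssim|z||\partial u|$. The reverse inequality holds on any closed cone that meets $\{r=|t|\}$ only at the origin. A fixed Lorentz transformation changes $|\Gamma u|$ by a bounded factor.

The stress-energy tensor is
\[
T_{\mu\nu}=\partial_\mu u\,\partial_\nu u-g_{\mu\nu}\bigl(\tfrac12\partial u\cdot\partial u-\tfrac1{p+1}|u|^{p+1}\bigr).
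\]
For a vector field $X$ and a function $w$, put
\[
J_\mu[X,w]=T_{\mu\nu}X^\nu+wu\,\partial_\mu u-\tfrac12u^2\partial_\mu w.
\]
Solutions of \eqref{nlw} satisfy
\begin{equation}\label{mult}
\begin{aligned}
\partial^\mu J_\mu[X,w]={}&\partial_\mu X_\nu\,\partial^\mu u\,\partial^\nu u+(w-\tfrac12\Div X)\,\partial u\cdot\partial u\\
&+\tfrac12u^2\,\Box w+\bigl(\tfrac1{p+1}\Div X-w\bigr)|u|^{p+1}.
\end{aligned}
\end{equation}
For free waves the same identity holds with all terms $|u|^{p+1}$ omitted.

\begin{lemma}[Self-similar current]\label{L:ss}
In $\{r<t\}$ let $\tau=\sqrt{t^2-r^2}$ and
\[
J_\mu=\tau^{-1}\bigl(T_{\mu\nu}z^\nu+d\,u\,\partial_\mu u\bigr)+\tfrac d2\tau^{-3}u^2z_\mu .
\]
Then $\partial^\mu J_\mu=\tau^{-3}(Su)^2$. If $\psi$ is homogeneous of degree zero, then
\[
J\cdot\partial\psi=\tau^{-1}Su\;\partial u\cdot\partial\psi .
\]
\end{lemma}

\begin{proof}
Take $X=z/\tau$ and $w=d/\tau$. Then $\Div X=N/\tau$, and the right side of \eqref{mult} equals $\tau^{-3}((Zu)^2-d^2u^2)$. Now add
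\[
\partial^\mu(d\,\tau^{-3}u^2z_\mu)=\tau^{-3}(2d\,uZu+2d^2u^2).
\]
The last claim holds because $J_\mu-\tau^{-1}Su\,\partial_\mu u$ is a multiple of $z_\mu$.
\end{proof}

Next we modify the multiplier of Morawetz \cite{Mor} so that it vanishes near the axis. For $L\geq0$ let $m=(L^2+|z|^2)^{1/2}$.

\begin{lemma}[Morawetz current away from the axis]\label{L:mor}
There is $\beta_0\in(0,\frac1{100}]$ with the following property. For $0<\beta\leq\beta_0$ there are $X$ and $w$, supported in $\{r\geq\beta m\}$, smooth and homogeneous of degrees $0$ and $-1$ in $(z,L)\ne0$, such that
\[
\cM_L:=\partial^\mu J_\mu[X,w]=B_L+\omega_Lu^2+O(m^{-1}|u|^{p+1}).
\]
Here $B_L$ is a non-negative quadratic form in $\partial u$, and $|\omega_L|\lesssim m^{-3}$. Moreover:
\begin{itemize}
\item[(i)] Where $r\geq5\beta m$, we have $B_L\gtrsim m^{-3}(|\Gamma u|^2+L^2|\partial u|^2)$.
\item[(ii)] Where $r\geq m/10$, we have $\omega_L\gtrsim m^{-3}$. In that region $B_L$ is the sum of a positive multiple of $L^2m^{-3}|\partial u|^2$ and a non-negative form in $\Gamma u$ whose coefficients are smooth in $(z,L)$.
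\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth convex function $G$ with $G=0$ on $(-\infty,1]$, $G'=1$ on $[4,\infty)$, and $0<G'\lesssim G''$ on $(1,3]$. Choose smooth monotone functions $\theta_1,\theta_2,\theta_3$ as follows: $\theta_1$ passes from $0$ to $1$ on $[2,\frac52]$, $\theta_2$ from $1$ to $0$ on $[\frac52,3]$, and $\theta_3$ from $0$ to $1$ on $[4,5]$. All four functions are evaluated at $\sigma=r/(\beta m)$. For constants $\beta\ll\eps\ll\eps_0\ll1$, set
\[
X_\nu=\partial_\nu(\beta mG)+\eps\theta_1\partial_\nu m,\qquad
w=\tfrac12\Div X-\eps_0\frac{G'\theta_2}{\beta m}+\frac\eps4\,\theta_3\frac{z\cdot z}{m^3}.
\]
Write $\xi^\mu=\partial^\mu u$. The Hessian of $m$, evaluated on $\xi$, is
\[
H=m^{-3}\bigl(L^2|\xi|^2+|z\wedge\xi|^2\bigr)\leq m^{-1}|\xi|^2,
\]
and $|z\wedge\xi|^2+(Zu)^2=|\Gamma u|^2$. By \eqref{mult},
\begin{align*}
B_L={}&\frac{G''}{\beta m}\bigl(u_r-\beta\sigma\,\xi^\mu\partial_\mu m\bigr)^2+\frac{G'}r\bigl(|\nabla u|^2-u_r^2\bigr)-\eps_0\frac{G'\theta_2}{\beta m}\,\xi\cdot\xi\\
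&+\bigl(\eps\theta_1-\beta(\sigma G'-G)\bigr)H+\eps\theta_1'\,(\xi^\mu\partial_\mu\sigma)(\xi^\nu\partial_\nu m)
+\frac\eps4\,\theta_3\frac{(z\cdot z)(\xi\cdot\xi)}{m^3}.
\end{align*}

The first two terms are non-negative. For $\sigma\leq3$ and $\eps_0$ small, their sum is at least $\frac{G'}{\beta m}(2\eps_0|\nabla u|^2-C\beta^2|\xi|^2)$. Hence the first line is at least $\frac{\eps_0}2\theta_2\frac{G'}{\beta m}|\xi|^2$. As $0\leq\sigma G'-G\leq4G'$, this absorbs the negative part of the second line when $\sigma\leq\frac52$.

When $\sigma\geq\frac52$, the coefficient of $H$ is at least $\eps/2$ and $\theta_1'=0$. Also, $(z\cdot z)(\xi\cdot\xi)$ equals $(Zu)^2$ plus the squares of the rotations minus the squares of the boosts. This proves all the claims about $B_L$.

Finally, where $r\geq m/10$, the function $w$ is $\frac{N-1}{2r}$ plus $O(\eps)$ times symbols of order $-1$. Thus
\[
\omega_L=\tfrac12\Box w=\tfrac{(N-1)(N-3)}{4r^3}+O(\eps m^{-3}).\qedhere
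\]
\end{proof}

We close this section with a version of Rellich's uniqueness theorem \cite{Rellich}. Let $Y$ be a real, $L^2$-normalized spherical harmonic of degree $k$, and write $v_Y(t,r)$ for the corresponding coefficient of a function $v$. A \emph{test wave} is a function
\[
\Phi(t,x)=r^{-d}\,Y(x/r)\int f(\nu)\,H^{(i)}_{d+k}(|\nu|r)\,e^{\mathrm i\nu t}\,d\nu ,
\]
where $H^{(i)}$, $i=1,2$, is a Hankel function and $f\in C_c^\infty(\R\setminus\{0\})$. It solves $\Box\Phi=0$ off the axis. The asymptotics of the Hankel functions give
\begin{equation}\label{Phi}
|\partial^\alpha\Phi|\lesssim_{\alpha,M,r_0}r^{-\frac{N-1}2}\jb{|t|-r}^{-M}\qquad\text{for }r\geq r_0>0.
\end{equation}

\begin{definition}
Let $v\in L^2_{\rm loc}(\{r>0\})$ solve $\Box v=0$. Assume that, for each $r_0>0$, its $L^2$ norm on $\{|z|\leq R,\ r\geq r_0\}$ grows at most polynomially in $R$. We call $v$ \emph{non-radiating} if
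\begin{equation}\label{nonrad}
\int v\,\Box(\Xi\Phi)\,dz=0
\end{equation}
for all test waves $\Phi$. Here $\Xi$ is any smooth function with bounded derivatives that vanishes for $r\leq C^{-1}$ and equals $1$ for $r\geq C+|t|/2$, for some $C$. By \eqref{Phi}, the integral converges and does not depend on $\Xi$.
\end{definition}

\begin{lemma}[Non-radiating free waves]\label{L:liouville}
Let $v$ be non-radiating, and suppose that
\begin{equation}\label{growth}
R^{-3/2}\|v\|_{L^2(|t|\leq R\leq r\leq2R)}\lesssim R^{1/4}\qquad\text{for }R\geq1.
\end{equation}
Then each $v_Y$ is a finite linear combination of homogeneous solutions
\[
\Psi_i=r^{2-N-k}\bigl(t^i+a_1t^{i-2}r^2+a_2t^{i-4}r^4+\cdots\bigr)
\]
that are polynomial in $t$ and have degree $i+2-N-k\leq-d$.
\end{lemma}

\begin{proof}
The Fourier transform of $v_Y$ in $t$ solves a Bessel equation in $r$. On $\{\nu\neq0\}$ it is therefore a combination of the two functions $r^{-d}H^{(i)}_{d+k}(|\nu|r)$, with distributions in $\nu$ as coefficients. If $\Xi$ depends only on $r$, then \eqref{nonrad} says that its Wronskians with both functions vanish. So the Fourier transform is supported at $\nu=0$, and $v_Y=\sum_{i\leq I}A_i(r)t^i$ with
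\[
\bigl(\partial_r^2+\tfrac{N-1}r\partial_r-\tfrac{k(k+N-2)}{r^2}\bigr)A_i=(i+1)(i+2)A_{i+2}.
\]
The kernel of this operator is spanned by $r^k$ and $r^{2-N-k}$. By downward induction, each $A_i$ is a finite sum of integer powers of $r$, with logarithms accompanying only non-negative powers. Condition \eqref{growth} excludes all monomials of total degree greater than $-d$. The remaining monomials of each fixed degree add up to a solution. Its leading coefficient in $t$ lies in the kernel, and so is a multiple of $r^{2-N-k}$.
\end{proof}

\section{NLW background}

We use the local theory for $N\geq6$ from \cite{BCLPZ}. Each datum in $\cH$ has a unique maximal solution. The solution depends continuously on the datum, in $C_t\cH\cap L^q_{t,x}$, on compact subintervals of its lifespan. Small data give global solutions that are small in $L^\infty_t\cH\cap L^q_{t,x}$.

Solutions have finite speed of propagation and satisfy \eqref{mult} in the sense of distributions. As usual, the latter follows by mollification, because $\partial u$ and $F(u)$ lie in dual Strichartz spaces.

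From now on, $u$ is a non-zero solution with the compactness property, and implicit constants may depend on it. Let $\cK$ be the closure of the set \eqref{orbit}. Both $E$ and $P$ are constant on $\cK$. Since the energy is coercive near zero, $0\notin\cK$.

Let $\cF$ be the family of all solutions $v$, equipped with functions $\lambda(t)$ and $x(t)$, for which the pairs \eqref{orbit} lie in $\cK$. Put $\zeta(t)=(t,x(t))$. We call $v$ \emph{normalized} if $\lambda(0)=1$ and $\zeta(0)=0$. The \emph{normalization of $v$ at time $t$} is $\lambda(t)^dv(\zeta(t)+\lambda(t)z)$.

The following facts are standard; compare \cite{KM,DKM15} and, for (iv), the argument of Killip and Visan \cite[Proposition~4.1]{KV}.

\begin{lemma}\label{L:basic}
The following statements hold uniformly for $v\in\cF$.
\begin{itemize}
\item[(i)] Every sequence of normalized elements has a subsequence that converges to a normalized element of $\cF$, on compact subintervals of the lifespan of the limit. On such intervals the scales stay bounded above and below.
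\item[(ii)] For each small $c>0$, the lifespan contains $[t-c\lambda(t),t+c\lambda(t)]$. On this interval $\lambda\sim\lambda(t)$ and $\|v\|_{L^q_{t,x}}\lesssim1$. Moreover, $\int_t^{t+c\lambda(t)}\!\int|v|^{p+1}\gtrsim_c\lambda(t)$.
\item[(iii)] For each $\eps>0$ there is $A$ such that, on $\{|x-x(t_0)|\geq A\lambda(t_0)+|t-t_0|\}$, $v$ agrees with a global solution of norm at most $\eps$ in $L^\infty_t\cH\cap L^q_{t,x}$.
\item[(iv)] $\lambda(t)\lesssim\lambda(t_0)+|t-t_0|$ and $|x(t)-x(t_0)|\leq|t-t_0|+C\lambda(t)+C\lambda(t_0)$.
\item[(v)] At a finite endpoint $t_*$ of the lifespan, $\lambda(t)\to0$, $x(t)$ has a limit $x_*$, and $v$ is supported in $\{|x-x_*|\leq|t-t_*|\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from continuous dependence. Indeed, if $v_n[t_n]$ has a non-zero limit, then its parameters cannot degenerate, since otherwise it would tend weakly to zero. Part (ii) follows from (i), because a non-zero solution cannot vanish on a time interval. For (iii), cut off the data at time $t_0$ and use finite speed of propagation.

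By (iii), a definite portion of the norm of $v[t]$ lies in the ball of radius $A\lambda(t_0)+|t-t_0|$ about $x(t_0)$. By compactness, this ball has radius $\gtrsim\lambda(t)$ and comes within $C\lambda(t)$ of $x(t)$. This gives (iv). Part (v) follows from (ii), (iv), and (iii), by letting $t_0\to t_*$.
\end{proof}

The next lemma is the virial argument of \cite{DKM15} in tensor form.

\begin{lemma}[Long intervals]\label{L:virial}
Let $v_n\in\cF$, and let $[t_n^-,t_n^+]$ be intervals in their lifespans with $\lambda_n(t_n^\pm)=o(t_n^+-t_n^-)$. Then $E>0$, the vector $\ell=P/E$ satisfies $|\ell|<1$, and
\[
\frac{x_n(t_n^+)-x_n(t_n^-)}{t_n^+-t_n^-}\to\ell,\qquad
\frac1{t_n^+-t_n^-}\int_{t_n^-}^{t_n^+}\|(\partial_t+\ell\cdot\nabla)v_n\|_{L^2}^2\,dt\to0.
\]
\end{lemma}

\begin{proof}
Rescale so that the interval is $[0,1]$ and $x_n(0)=0$. Along a subsequence, $x_n(1)\to y$ with $|y|\leq1$. Put $V=(1,y)$. Write $[\,\cdot\,]$ for the limit, along a further subsequence, of the integral against $\theta(r/3)$ over $[0,1]\times\R^N$.

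By Lemma~\ref{L:basic}(iii), the solutions tend to zero in energy on $\{r\geq2\}$. At times $0$ and $1$ they concentrate at $0$ and $y$. We integrate the identities
\[
\partial_\alpha(z^\mu T^{\alpha\nu})=T^{\mu\nu},\qquad
\partial^\mu(v\,\partial_\mu v)=\partial v\cdot\partial v-|v|^{p+1}
\]
and find
\[
[T^{\mu\nu}]=V^\mu(E,P)^\nu,\qquad[\partial v_n\cdot\partial v_n]=[|v_n|^{p+1}]=:\Pi.
\]
Here $\Pi>0$ by Lemma~\ref{L:basic}(ii) and (iv). The symmetry of $T$ gives $P=Ey$. Hence
\[
[\partial^\mu v_n\,\partial^\nu v_n]=EV^\mu V^\nu+\tfrac\Pi Ng^{\mu\nu}.
\]
Taking the trace gives $E(1-|y|^2)=\Pi/N$. So $E>0$, $|y|<1$, and $y=\ell$. Contracting with $V_\mu V_\nu$ now gives $[(V^\mu\partial_\mu v_n)^2]=0$.
\end{proof}

\section{Compact solutions are global and sub-luminal}\label{S:global}

\begin{proposition}\label{P:global}
Every element of $\cF$ is global.
\end{proposition}

\begin{proof}
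Suppose that $v\in\cF$ has a bounded lifespan. Lemma~\ref{L:virial}, applied to intervals exhausting the lifespan, gives $(\partial_t+\ell\cdot\nabla)v=0$. This is impossible, since the support of $v$ shrinks to a point.

Otherwise, after translating and possibly reversing time, a non-global $v$ has lifespan $(0,\infty)$ and support in $\{r\leq t\}$. Fix $\ell_0$ with $|\ell_0|<1$ and put
\[
y=\frac{x+\ell_0}{t+1},\qquad\rho=(1-|y|^2)^{-1/2},\qquad S_0=(t+1)(\partial_t+y\cdot\nabla)+d.
\]
We apply Lemma~\ref{L:ss} with vertex $(-1,-\ell_0)$ and integrate by parts in $x$. This shows that the self-similar energy
\[
\tilde E(t)=\int\rho\Bigl(\frac{(S_0v)^2+d(d+1)v^2}{2(t+1)^2}+\frac{|\nabla v|^2-(y\cdot\nabla v)^2}2-\frac{|v|^{p+1}}{p+1}\Bigr)dx
\]
of \cite{KM} satisfies
\begin{equation}\label{KM}
\tilde E'(t)=-(t+1)^{-3}\int\rho^3(S_0v)^2\,dx.
\end{equation}
For $t\geq1$ we have $\rho\lesssim(t/(t-r))^{2/3}$ on the support of $v$. Also $p+1=\frac23+\frac23q$, and $\int v^2(t-r)^{-2}\,dx\lesssim1$ by Hardy's inequality. H\"older's inequality therefore gives
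\begin{equation}\label{wpot}
\frac1R\int_\Omega\rho|v|^{p+1}\lesssim\|v\|_{L^q(\Omega)}^{2q/3}\qquad\text{for }\Omega\subset[R,2R]\times\R^N,\ R\geq1.
\end{equation}

\emph{Step 1: $\tilde E$ is bounded below.} If $\lambda(t)\gtrsim t$ for large $t$, this follows from \eqref{wpot} and Lemma~\ref{L:basic}(ii). Otherwise there are $t_n\to\infty$ with $\lambda(t_n)=o(t_n)$. Then $x(t_n)=\ell t_n+o(t_n)$ by Lemma~\ref{L:virial}.

Put $c=(1-|\ell|)/2$ and consider the slab $t_n\leq t\leq(1+c)t_n$. On its part where $|x-x(t_n)|\leq t-t_n+o(t_n)$, the weight $\rho$ is bounded. On the rest, $\|v\|_{L^q}\to0$ by Lemma~\ref{L:basic}(iii). By \eqref{wpot}, the averages of $\tilde E$ over these slabs are bounded below. As $\tilde E$ is monotone, the claim follows.

\emph{Step 2: $\lambda(t)=o(t)$ as $t\to\infty$.} Suppose that $\lambda(t_n)\sim t_n\to\infty$. On a time interval about $1$, a subsequence of $t_n^dv(t_nz)$ converges to a non-zero solution. By Step 1 and \eqref{KM}, the limit is annihilated by $S$. So it equals $t^{-d}W(x/t)$, with $W\in H^1_0(\{|y|<1\})$.

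The upper bound on $\tilde E$, together with \eqref{wpot} and Fatou's lemma, gives
\[
\int\rho\bigl(|\nabla W|^2-(y\cdot\nabla W)^2\bigr)\,dy<\infty.
\]
This is the Dirichlet integral of $W$ on the hemisphere $S^N_+$ lying over the unit ball. Hardy's inequality gives $\int W^2(1-|y|)^{-2}dy<\infty$, so $W\in H^1_0(S^N_+)$. The equation for $W$ is
\[
-\Delta_{S^N}W+d(d+1)W=F(W).
\]
Stereographic projection turns $W$ into a non-zero $H^1_0$ solution of $-\Delta Q=F(Q)$ on a ball. No such solution exists, by Pohozaev's theorem \cite[Theorem~III.1.3]{Struwe}.

\emph{Step 3: Conclusion.} By Step 2 and Lemma~\ref{L:virial}, $x(t)=\ell t+o(t)$. Take $\ell_0=\ell$. As $t\to0$, the solution concentrates at $y=\ell$, and so
\[
\tilde E(0+)=(1-|\ell|^2)^{-1/2}(E-\ell\cdot P).
\]
As $t\to\infty$, it concentrates at $y=\ell$ again. In the slabs of Step 1, the region where $\rho$ is unbounded contributes at least $-o(1)$ to the average of $\tilde E$, by \eqref{wpot}. Hence $\tilde E(\infty)\geq\tilde E(0+)$, and \eqref{KM} forces $S_0v=0$. Thus the support of $v$, in the variable $y$, is independent of time. Since it shrinks to a point as $t\to0$, we get $v=0$, a contradiction.
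\end{proof}

\begin{corollary}\label{C:line}
We have $E>0$ and $|\ell|<1$, where $\ell=P/E$. For each $\eps>0$, all normalized $v\in\cF$ satisfy
\[
\lambda(t)+|x(t)-\ell t|\leq\eps|t|+C_\eps\qquad\text{for all }t\in\R.
\]
\end{corollary}

\begin{proof}
Suppose that $v_n$ are normalized, $|t_n|\to\infty$, and $\lambda_n(t_n)\geq\eps|t_n|$. The normalizations at $t_n$ have scale $1/\lambda_n(t_n)\to0$ at the bounded times $-t_n/\lambda_n(t_n)$. This contradicts Lemma~\ref{L:basic}(i), because the limit is global. The remaining claims follow from Lemmas~\ref{L:virial} and~\ref{L:basic}(iv).
\end{proof}

For the rest of the paper, $u$ is normalized, and $(t,x)$ denote coordinates in a Lorentz frame in which the line of velocity $\ell$ through the origin is the axis. We call the original frame the \emph{laboratory} frame and write $t'$ for its time variable. We will not solve any Cauchy problem in the new frame. Elements of $\cF$ are simply regarded as functions in $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}(\R^{1+N})$ that satisfy \eqref{nlw} and \eqref{mult}. Theorem~\ref{T:main} now amounts to the statement $u_t=0$.

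For $v\in\cF$, define the distance to the core by
\[
\delta(z)=\inf_{t'}\bigl(\lambda(t')+|z-\zeta(t')|\bigr).
\]
This is a positive Lipschitz function. By Corollary~\ref{C:line}, uniformly over normalized $v$,
\begin{equation}\label{delta}
|\delta(z)-r|\leq\eps|z|+C_\eps .
\end{equation}

\begin{lemma}[Behaviour at large scales]\label{L:down}
Let $v_n\in\cF$ be normalized, let $R_n\to\infty$, and put $U_n(z)=R_n^dv_n(R_nz)$. Then $U_n$ is bounded in $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}(\R^{1+N})$. It tends to zero in these spaces off the axis, and in $L^2_{\rm loc}(\R^{1+N})$. For each compact $A\subset\{r>0\}$ there is a compact $A'\subset\{r>0\}$ such that
\begin{equation}\label{pot}
\int_A|U_n|^{p+1}\leq o(1)\int_{A'}|\Gamma U_n|^2+U_n^2 .
\end{equation}
\end{lemma}

\begin{proof}
On laboratory time slices, $U_n$ is bounded in $\cH$. By Corollary~\ref{C:line} and compactness, its energy and $L^{p+1}$ norms on these slices tend to zero uniformly on compact sets off the axis. This gives the first claims. Away from the light cone, Sobolev's inequality on laboratory slices also gives \eqref{pot}.

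Near the light cone, we use instead the laboratory spheres $\Sigma$ centered on the laboratory time axis. These avoid our axis, which is timelike. By H\"older's and Sobolev's inequalities on $\Sigma$,
\[
\int_\Sigma|U_n|^{p+1}\lesssim\|U_n\|_{L^{2(N-1)/(N-2)}(\Sigma)}^{p-1}\|U_n\|_{H^1(\Sigma)}^2 .
\]
The first factor is $o(1)$ by the trace theorem. The second involves only $U_n$ and its rotations.
\end{proof}

We write $U_s(z)=2^{ds}u(2^sz)$. Given $0<\gamma\leq\frac1{100}$, let
\[
A_\gamma=\{\tfrac12\leq|z|\leq2,\ r\geq\gamma|z|\},
\]
and for integers $s\geq1$ set
\begin{equation}\label{norms}
h_s^2=\int_{A_\gamma}|\partial U_s|^2+U_s^2,\qquad c_s^2=\int_{A_\gamma}|\Gamma U_s|^2+U_s^2 .
\end{equation}
We also put $h_0=c_0=1$. Then $c_s\lesssim h_s\to0$. The aperture $\gamma$ will be fixed in Proposition~\ref{P:axis}, and \eqref{kappa} refers to that choice.

\section{Rapid decay implies stationarity}\label{S:rapid}

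The results of this section hold for every normalized element of $\cF$ and every $\gamma\leq\frac1{100}$.

Let $\chi=\chi_0(t/\jb x)$. Here $\chi_0$ is smooth and non-decreasing, passes from $0$ to $1$ on $[-\frac14,\frac14]$, has positive derivative on $[-\frac18,\frac18]$, and satisfies $\chi_0(-a)=1-\chi_0(a)$.

For $L\geq1$, let $J$ and $\tau$ be as in Lemma~\ref{L:ss}, but with vertex $(-L,0)$. Put $S_L=S+L\partial_t$. Let $\psi=\theta(4r/(t+L))$ for $t>-L$, and $\psi=0$ otherwise. On the support of $\chi\psi$ we have $\tau\sim t+L\sim m$. The divergence of $\chi(\psi J_\mu-T_{\mu0})$ is the sum of
\begin{gather*}
\cD_L=\chi\psi\,\tau^{-3}(S_Lu)^2,\qquad
\cE_L=\chi\tau^{-1}S_Lu\;\partial u\cdot\partial\psi,\\
\cW_L=(\psi J_\mu-T_{\mu0})\,\partial^\mu\chi .
\end{gather*}

The error $\cE_L$ is supported where $m/10\leq r\leq(t+L)/2$. In that region, either $|z|\lesssim L$ or $z$ lies well inside the light cone. Hence, on the support of $\cE_L$,
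\begin{equation}\label{Ebound}
|\cE_L|\lesssim m^{-1}|\partial u|^2+m^{-3}u^2\lesssim m^{-3}\bigl(|\Gamma u|^2+L^2|\partial u|^2+u^2\bigr).
\end{equation}
The flux $\cW_L$ is supported in the wedge $\{|t|\leq\jb x/4\}$. There
\begin{equation}\label{Wbound}
|\cW_L|\lesssim m^{-1}\bigl(|\partial u|^2+|u|^{p+1}+\jb z^{-2}u^2\bigr),
\end{equation}
because $\psi\tau^{-1}(t+L,x)$ differs from the unit time vector by $O(r/m)$. On the part of the wedge where $|z|\geq2L$ we have $\psi=0$. Since $|\nabla\chi|\leq\chi_t/4$, it follows that
\begin{equation}\label{Wsign}
\cW_L\geq\chi_t\bigl(\tfrac14|\partial u|^2-|u|^{p+1}\bigr)\qquad\text{for }|z|\geq2L.
\end{equation}

\begin{lemma}[Localized monotonicity]\label{L:mono}
For each $L\geq1$,
\[
\lim_{R\to\infty}\int\theta_R\,(\cD_L+\cE_L+\cW_L)\,dz=0.
\]
\end{lemma}

\begin{proof}
The integral equals $-\int\chi(\psi J_\mu-T_{\mu0})\partial^\mu\theta_R$. Put $U(z)=R^du(Rz)$. For $R\gg L$, this expression is bounded by a multiple of
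\[
\int_{1\leq|z|\leq2}r\bigl(|\partial U|^2+|U|^{p+1}\bigr)+|U||\partial U|+U^2 ,
\]
which tends to zero by Lemma~\ref{L:down}.
\end{proof}

\begin{proposition}\label{P:rapid}
Suppose that $h_s\lesssim2^{-\kappa s}$.
\begin{itemize}
\item[(i)] If $\kappa>\frac12$, then $u_t=0$.
\item[(ii)] If $0<\kappa<\frac12$, then $\|U_s\|_{L^2(10\leq t\leq20,\ r\leq2)}\lesssim2^{-\kappa s}$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{Ebound}, $\int|\cE_L|\lesssim L^{-2\kappa}$. The expression in parentheses in \eqref{Wbound} has integral $O(2^{(1-2\kappa)s})$ over the part of the wedge where $\jb z\sim2^s$. For the potential term, this uses Sobolev's inequality on laboratory slices.

(i) Here the expression just mentioned is integrable over the whole wedge. Multiply Lemma~\ref{L:mono} by $L$ and let $L\to\infty$. Pointwise, $L\cD_L\to\chi u_t^2$ and
\[
L\cW_L\to\cW_\infty:=(T_{\mu j}x^j+d\,u\,\partial_\mu u)\,\partial^\mu\chi .
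\]
Fatou's lemma and dominated convergence give
\[
\int\chi u_t^2+\int\cW_\infty\leq0.
\]
The same argument applies to $u(-t,x)$. As $\chi(-t,x)=1-\chi(t,x)$, it yields
\[
\int(1-\chi)u_t^2-\int\cW_\infty\leq0.
\]
Adding the two inequalities proves (i).

(ii) Now $\int|\cW_L|\lesssim L^{-2\kappa}$, so $\int\cD_L\lesssim L^{-2\kappa}$. Since $S=2S_L-S_{2L}$,
\[
\int_{t\geq L,\ r\leq t/4}t^{-3}(Su)^2\,dz\lesssim L^{-2\kappa}.
\]
Put $W(\sigma,y)=e^{d\sigma}u(e^\sigma,e^\sigma y)$ for $|y|\leq\frac14$. The last bound reads
\[
\int_{\sigma_0}^\infty\|\partial_\sigma W\|_{L^2_y}^2\,d\sigma\lesssim e^{-2\kappa\sigma_0}.
\]
By Lemma~\ref{L:down}, $W$ tends to zero in $L^2$ on unit intervals of $\sigma$. Integrating from infinity gives $\|W(\sigma)\|_{L^2_y}\lesssim e^{-\kappa\sigma}$, which implies (ii).
\end{proof}

\section{Control near the axis}\label{S:axis}

\begin{lemma}[Finite order of vanishing]\label{L:order}
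There is $K_0$ such that no normalized $v\in\cF$ satisfies $h_s(v)=O(2^{-K_0s})$ with $\gamma=\frac1{100}$.
\end{lemma}

\begin{proof}
If $K_0\geq1$, then such a $v$ is stationary by Proposition~\ref{P:rapid}; say $v=Q(x)$. The stationary states arising in this way differ from first components of elements of $\cK$ by a fixed linear change of variables. They therefore lie in a compact set of non-zero solutions in $\dot H^1$.

The same is true of their Kelvin transforms $Q^*(y)=|y|^{2-N}Q(y/|y|^2)$, which solve the same equation. By compactness, $|Q^*|^{p-1}$ is uniformly small in $L^{N/2}$ on small balls. Hence the $Q^*$ are uniformly bounded \cite{Trudinger}. By unique continuation and compactness, their $L^2$ norms on any fixed ball are bounded below.

The doubling inequality of Garofalo and Lin \cite{GL}, for $\Delta$ plus a bounded potential, now gives
\[
\|Q^*\|_{L^2(|y|\leq\rho)}\gtrsim\rho^{K_1}\qquad\text{for }\rho\leq1,
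\]
with $K_1$ independent of $Q$. This contradicts the assumed decay if $K_0$ is large.
\end{proof}

Set $\tilde c_s=\sup_{s'\geq0}2^{-|s-s'|}c_{s'}$, and define $\tilde h_s$ in the same way. The next proof is a weighted blow-up argument of a kind familiar in elliptic theory; compare \cite{Simon}.

\begin{proposition}\label{P:axis}
The aperture $\gamma$ can be chosen so that the following holds. For every compact $A\subset\{r>0\}$ and all sufficiently large $s$,
\[
\|\Gamma U_s\|_{L^2(A)}+\|U_s\|_{L^2(A)}\leq C_A\tilde c_s,\qquad\|U_s\|_{H^1(A)}\leq C_A\tilde h_s .
\]
For $A=\{|z|\leq R,\ r\geq r_0\}$, the constant $C_A$ grows at most polynomially in $R$.
\end{proposition}

\begin{proof}
Fix $K>K_0+1$ with $K+d\notin\mathbb Z$. Define the bounded, scale-invariant quantity $a(z)\geq0$ by
\[
a(z)^2=\delta(z)^{-1}\int_{B(z,\delta(z)/10)}|\partial u|^2+\delta(z)^{-2}u^2 .
\]
Let
\[
M_s=\sup_{r\leq\jb z/4}a(z)\Bigl(\frac{\delta(z)}{\jb z}\Bigr)^K2^{-|s-\log_2\jb z|},
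\]
and choose a point $z_s$ at which at least half of this supremum is attained. We claim that
\begin{equation}\label{claim}
\gamma_0:=\inf_s\frac{\delta(z_s)}{\jb{z_s}}>0.
\end{equation}

Grant this for now, and take $\gamma=\min\{\gamma_0,1\}/100$. If $|z_s|$ is large, then by \eqref{delta} the ball defining $a(z_s)$ lies in $\{\gamma|z|\leq r\leq|z|/2\}$. So $a(z_s)\lesssim c_{s'}$, where $s'$ is the integer nearest to $\log_2|z_s|$. If $|z_s|$ is bounded, then $a(z_s)\lesssim c_0$. In both cases $M_s\lesssim\tilde c_s$. The part of $A$ where $r\geq\gamma|z|$ is controlled directly by \eqref{norms}. By \eqref{delta}, for large $s$ the rest of $2^sA$ is covered by polynomially many balls $B(z,\delta(z)/10)$ with $\delta(z)\sim r$. The proposition follows.

Suppose that \eqref{claim} fails along a sequence $z_n$ of these points, and put $\delta_n=\delta(z_n)$. Then $|z_n|\to\infty$ and $r(z_n)=o(|z_n|)$. By the choice of $z_n$,
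\begin{equation}\label{peak}
a(z)\lesssim\bigl(\delta_n/\delta(z)\bigr)^Ka(z_n)\qquad\text{for }|z-z_n|\leq|z_n|/10.
\end{equation}
Choose $t_n'$ with $\lambda(t'_n)+|z_n-\zeta(t_n')|\leq2\delta_n$, and let $v_n$ be the normalization of $u$ at $t_n'$. After passing to a subsequence, there are two cases.

\emph{Case 1: $\delta_n\lesssim\lambda(t_n')$.} A subsequence of $v_n$ converges to a normalized $v\in\cF$. By \eqref{peak}, and \eqref{delta} applied to $v_n$, the limit satisfies $h_s(v)\lesssim2^{-Ks}$. This contradicts Lemma~\ref{L:order}.

\emph{Case 2: $\delta_n/\lambda(t_n')\to\infty$.} Lemma~\ref{L:down} applies to $V_n(z)=\delta_n^du(\zeta(t_n')+\delta_nz)$. The corresponding distance functions converge to $r$, locally uniformly. By \eqref{peak}, a subsequence of $V_n/a(z_n)$ converges weakly in $H^1_{\rm loc}(\{r>0\})$ to some $v$, and
\begin{equation}\label{vK}
r^{-3/2}\|v\|_{L^2(B(z,r/20))}\lesssim r^{-K}\qquad\text{whenever }r=r(z)>0.
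\end{equation}
Since $p\leq2$, on compact sets off the axis we have $\|F(V_n)\|_{L^1}\lesssim\|V_n\|_{L^2}^p=o(a(z_n))$. Thus $\Box v=0$.

With $\Xi=1-\theta(r/R)$, the integral in \eqref{nonrad} is $O(R^{1-K})$. So $v$ is non-radiating. By \eqref{vK}, $v_Y$ does not grow in $t$, so Lemma~\ref{L:liouville} shows that it is a multiple of $r^{2-N-k}$. As $K+d\notin\mathbb Z$, \eqref{vK} forces $v=0$. By Rellich's compactness theorem, $V_n/a(z_n)\to0$ in $L^2_{\rm loc}(\{r>0\})$.

Now apply Lemma~\ref{L:mor} to $V_n$ with $L=1$ and $\beta=\beta_0$, and integrate against $\theta_R$. The rescaled point $z_n$ has $|z|\leq2$ and $r\to1$, so $B_1$ controls $|\partial V_n|^2$ on the ball defining $a(z_n)$. For fixed $R$, the terms containing $V_n^2$ are $o(a(z_n)^2)$. So are those containing $|V_n|^{p+1}$, by \eqref{pot}. The remaining terms, in which $\theta_R$ is differentiated, are $O(R^{-2K}a(z_n)^2)$ by \eqref{peak}. Hence $1\lesssim R^{-2K}$, which is false for large $R$.
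\end{proof}

We now fix $\gamma$ as above, and take $\beta=\min\{\beta_0,\gamma/12\}$ in Lemma~\ref{L:mor}. By \eqref{pot} and Proposition~\ref{P:axis},
\begin{equation}\label{pot2}
\int_A|U_s|^{p+1}=o(\tilde c_s^2)\qquad\text{for every compact }A\subset\{r>0\}.
\end{equation}
The Morawetz current vanishes near the axis, so Lemma~\ref{L:down} gives
\begin{equation}\label{morid}
\lim_{R\to\infty}\int\theta_R\,\cM_L\,dz=0.
\end{equation}
Taking $R=2^{J+1}$ and using Lemma~\ref{L:mor}, we obtain the following.

\begin{corollary}\label{C:cacc}
Let $L=2^j$ with $j$ large, and let $J>j$. Then
\[
h_j^2+\sum_{s=j}^Jc_s^2\lesssim\int_{\substack{\beta m\leq r\leq m/10\\|z|\leq2^{J+2}}}\frac{u^2}{m^3}\,dz+o_j(1)\sum_{s=j-C}^{J+2}\tilde c_s^2+o_J(1).
\]
Here $o_j(1)\to0$ as $j\to\infty$, uniformly in $J$, and $o_J(1)\to0$ as $J\to\infty$ for fixed $j$.
\end{corollary}

\section{The far field does not radiate}\label{S:limits}

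\begin{lemma}\label{L:limit}
Let $0\leq\kappa\leq\frac12$ and $0<\eta\leq\frac{p-1}{10}$. Suppose that $s_n\to\infty$ and $\alpha_n>0$ satisfy
\begin{equation}\label{envelope}
c_{s_n+i}\lesssim\alpha_n2^{\eta|i|-\kappa i}\qquad\text{for all }i\geq-s_n .
\end{equation}
Then a subsequence of $U_{s_n}/\alpha_n$ converges, together with its $\Gamma$-derivatives, weakly in $L^2_{\rm loc}(\{r>0\})$. The limit $v$ satisfies the hypotheses of Lemma~\ref{L:liouville}. If $\kappa=0$, then also $Sv=0$.
\end{lemma}

\begin{proof}
By \eqref{envelope}, $\tilde c_{s_n}\lesssim\alpha_n$. Proposition~\ref{P:axis} therefore gives a limit $v$ of polynomial growth. As in Case 2 of its proof, $\Box v=0$. By \eqref{envelope}, the left side of \eqref{growth} is $O(R^{-\kappa}\max\{R^\eta,R^{-\eta}\})$ for all $R>0$.

To verify \eqref{nonrad}, take $\Xi=1-\theta(10r/\jb z)$. For fixed $s$,
\begin{equation}\label{duhamel}
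\int U_s\,\Box(\Xi\Phi)=\lim_{R\to\infty}\int\theta_R\,F(U_s)\,\Xi\Phi .
\end{equation}
To see this, test the equation with $\theta_R\Xi\Phi$. In the terms where $\theta_R$ is differentiated, move any derivative off $\Xi\Phi$ by an integration by parts. On $\{|z|\sim R\}$ we have $\|\Xi\Phi\|_{L^2}\lesssim R^{1/2}$. So these terms are bounded by the quantities $h_{s+i}$ with $2^i\sim R$, which tend to zero.

We now bound the right side of \eqref{duhamel}. For $0<\vartheta\leq1$, let $\Lambda_\vartheta$ be the part of $A_\gamma$ where $||t|-r|\leq\vartheta$. The one-dimensional inequality $\|f\|_{L^\infty}^2\lesssim\|f\|_{L^2}\|f\|_{H^1}$, applied across the light cone, gives
\[
\int_{\Lambda_\vartheta}U_s^2\lesssim\min\{c_s^2,\vartheta c_sh_s\}\lesssim\min\{c_s^2,\vartheta c_s\}.
\]
Put $p_0=(p-1)/4$. We use H\"older's inequality, and take the geometric mean of these two bounds with weight $\frac{3(p-1)}{2p}$ on the second. This yields
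\[
\int_{\Lambda_\vartheta}|U_s|^p\lesssim\vartheta^{1-\frac p2}\min\{c_s^2,\vartheta c_s\}^{\frac p2}\leq\vartheta^{\frac12+p_0}c_s^{1+p_0}.
\]
By \eqref{Phi} and rescaling, the region $|z|\sim2^i$ contributes to \eqref{duhamel} at most a multiple of
\[
2^{i/2}\int_{A_\gamma}|U_{s+i}|^p\,\jb{2^i(|t|-r)}^{-2}\lesssim2^{-p_0i}c_{s+i}^{1+p_0}.
\]
Only $i\geq-C$ occur. Since $\eta<p_0$ and $c_s\to0$, the sum over $i$ is $o(\alpha_n)$ when $s=s_n$. On the left side of \eqref{duhamel}, the function $\Box(\Xi\Phi)$ decays rapidly, so we may divide by $\alpha_n$ and pass to the limit. This proves \eqref{nonrad}.

Finally, let $\kappa=0$. A component $\Psi_i$ of degree less than $-d$ has degree at most $-d-\frac12$. It would violate the bound $O(R^{-\eta})$ as $R\to0$. So every $v_Y$ is homogeneous of degree $-d$, that is, $Sv=0$.
\end{proof}

\section{The resonant scenario}\label{S:res}

\begin{theorem}[No resonant far field]\label{T:res}
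We have $\kappa_*>0$.
\end{theorem}

Fix $\eta=\frac{p-1}{10}$ and define the envelope
\[
\bar c_s^2=\sum_{s'\geq0}2^{-2\eta|s-s'|}c_{s'}^2 .
\]
Then $\tilde c_s\leq\bar c_s\to0$ and $\bar c_{s+i}\leq2^{\eta|i|}\bar c_s$. For any sequence $s_n\to\infty$, Lemma~\ref{L:limit} applies with $\kappa=0$ and $\alpha_n=\bar c_{s_n}$. We also set
\[
b_s^2=\int_{\substack{1/2\leq|z|\leq2\\ \beta|z|\leq r\leq|z|/4}}U_s^2,\qquad
e_s^2=\int_{\substack{1\leq|z|\leq2\\|t|\leq r/8}}|\partial U_s|^2 .
\]
Both $b_s$ and $e_s$ are $O(\bar c_s)$.

\begin{lemma}\label{L:obs}
For each $\eps>0$ there is $C_\eps$ such that $b_s\leq\eps\bar c_s+C_\eps e_s$ for all large $s$.
\end{lemma}

\begin{proof}
If not, there are $s_n\to\infty$ with $b_{s_n}\geq\eps\bar c_{s_n}$ and $e_{s_n}=o(\bar c_{s_n})$. Let $v$ be the limit from Lemma~\ref{L:limit}. On the region defining $e_s$ we have $\partial v=0$ and $Sv=0$, so $v=0$ there. By Lemma~\ref{L:liouville}, each $v_Y$ is real analytic, so $v\equiv0$. The region defining $b_s$ stays away from the light cone. The convergence there is therefore weak in $H^1$ and strong in $L^2$. Thus $b_{s_n}=o(\bar c_{s_n})$, a contradiction.
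\end{proof}

By \eqref{Ebound} and Lemma~\ref{L:mor}, there is $\eps_1>0$ such that, for all $L\geq1$,
\begin{equation}\label{absorb}
\eps_1|\cE_L|\leq\tfrac12(B_L+\omega_Lu^2)\qquad\text{on the support of }\cE_L .
\end{equation}
Let $\phi_s=\theta_{2^s}-\theta_{2^{s-1}}\geq0$, and put
\[
I_{s,j}=\int\phi_s\,(\cM_{2^j}+\eps_1\cE_{2^j})\,dz .
\]
This vanishes for $s<j-C$. For large $j$, \eqref{absorb}, \eqref{pot2}, and Proposition~\ref{P:axis} give $I_{s,j}\geq-C\bar c_s^2$. Far from the vertex we can do better.

\begin{lemma}\label{L:error}
For each $\eps>0$ there is $i_0$ such that $I_{s,j}\geq-\eps\bar c_s^2$ whenever $j\geq0$ and $s\geq j+i_0$.
\end{lemma}

\begin{proof}
Let $s_n-j_n\to\infty$. Along a subsequence, $v_n=U_{s_n}/\bar c_{s_n}$ converges to some $v$ as in Lemma~\ref{L:limit}. After rescaling, the parameter $L$ becomes $2^{j_n-s_n}\to0$, and $\chi=1$ on the support of $\phi_0\,\partial\psi$. The potential terms are negligible by \eqref{pot2}.

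We split the support of $\phi_0$ in two. Where $\beta|z|\leq r\leq\frac35|z|$, we have $v_n\to v$ weakly in $H^1$ and strongly in $L^2$. There the part of the integrand that is quadratic in $\partial v_n$ is non-negative by \eqref{absorb}, and all coefficients converge uniformly. Where $r\geq\frac35|z|$, the term $\cE$ vanishes. There we discard the non-negative multiple of $L^2|\partial v_n|^2$. By Lemma~\ref{L:mor}(ii), what remains is a non-negative form in $(\Gamma v_n,v_n)$ with uniformly convergent coefficients.

The limiting $\cE$ term contains the factor $Sv=0$. So weak lower semicontinuity gives
\[
\liminf_{n\to\infty}\frac{I_{s_n,j_n}}{\bar c_{s_n}^2}\geq\int\phi_0\,\bigl(B_0[v]+\omega_0v^2\bigr)\,dz .
\]

We claim that the right side vanishes. It is continuous in the rotation-invariant norm $\|\Gamma v\|_{L^2(A_\beta)}+\|v\|_{L^2(A_\beta)}$, so we may assume that $v$ contains finitely many spherical harmonics. Then $v$ is smooth off the axis and homogeneous of degree $-d$. Hence $B_0[v]+\omega_0v^2$ is the divergence of a smooth field on $\R^{1+N}\setminus\{0\}$ that is homogeneous of degree $-N$. The flux of such a field through $\{|z|=\rho\}$ does not depend on $\rho$. Its divergence therefore integrates to zero against the radial function $\phi_0$.
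\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:res}]
Let $j$ be large, $L=2^j$, $J>j$, and $\Sigma=\sum_{s=j}^Jc_s^2$. By the definition of the envelope,
\[
\sum_{s=j-C}^{J+C}\bar c_s^2\lesssim\Sigma+\bar c_j^2+o_J(1).
\]
In Corollary~\ref{C:cacc}, the region $|z|\leq L$ contributes $O(\bar c_j^2)$ to the integral, and the rest contributes $O(\sum_{s=j}^{J+2}b_s^2)$. We apply Lemma~\ref{L:obs} with a fixed small $\eps$ and absorb the small multiples of $\Sigma$. This gives
\begin{equation}\label{first}
\Sigma\leq C_1\sum_{s=j+1}^{J-1}e_s^2+C\bar c_j^2+o_J(1).
\end{equation}

Next, add $\eps_1$ times Lemma~\ref{L:mono} to \eqref{morid}, with $R=2^J$. Dropping $\cD_L\geq0$, we get
\[
\eps_1\int\theta_{2^J}\cW_L+\sum_{s\leq J}I_{s,j}\leq o_J(1).
\]
By \eqref{Wbound} and \eqref{pot2}, the region $|z|\leq2L$ contributes to the integral at most a multiple of
\[
\sum_{0\leq s\leq j+1}2^{s-j}\bar c_s^2\lesssim\bar c_j^2 .
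\]
On the rest we use \eqref{Wsign} and \eqref{pot2}, noting that $\chi_t\gtrsim|z|^{-1}$ where $|t|\leq r/8$. Together with Lemma~\ref{L:error}, this shows that for each $\eps>0$ and all sufficiently large $j$,
\begin{equation}\label{second}
\sum_{s=j+1}^{J-1}e_s^2\leq\eps\Sigma+C_\eps\bar c_j^2+o_J(1).
\end{equation}
Take $\eps=1/(2C_1)$, combine \eqref{first} with \eqref{second}, and let $J\to\infty$. We find $j_0$ such that
\begin{equation}\label{tail}
\sum_{s\geq j}c_s^2\lesssim\bar c_j^2\qquad\text{for all }j\geq j_0 .
\end{equation}

In particular, $\sum c_s^2<\infty$. Let $0<\nu\leq\eta$. Multiply \eqref{tail} by $2^{\nu j}$ and sum over $j_0\leq j\leq M$. For some $s_1=s_1(\nu)$ and all $M\geq s_1$, this gives
\[
\frac1{2\nu}\sum_{s\geq s_1}2^{\nu\min\{s,M\}}c_s^2\leq C\sum_{s\geq0}2^{\nu\min\{s,M\}}c_s^2,
\]
with $C$ independent of $\nu$ and $M$. Choosing $\nu$ small and letting $M\to\infty$, we get $\sum2^{\nu s}c_s^2<\infty$. Corollary~\ref{C:cacc} and Proposition~\ref{P:axis} then give
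\[
h_j^2\lesssim\sum_{s\geq j-C}\tilde c_s^2\lesssim2^{-\nu j}.\qedhere
\]
\end{proof}

\section{The slowly decaying scenario}\label{S:slow}

\begin{theorem}[No slowly decaying far field]\label{T:slow}
The exponent $\kappa_*$ does not lie in $(0,\frac12]$.
\end{theorem}

\begin{proof}
Suppose that it does, and fix $0<\eta<\min\{\kappa_*,\frac{p-1}{10}\}$. Let $n\to\infty$ along a sequence on which $h_n=2^{-(\kappa_*+o(1))n}$. Choose $s_n$ to maximize $2^{\kappa_*s-\eta|s-n|}h_s$, and put $\alpha_n=h_{s_n}$. The maximum is at least $2^{-o(n)}$, while $2^{\kappa_*s}h_s\leq C_\eps2^{\eps s}$ for each $\eps>0$. Hence $s_n=n+o(n)$, and
\begin{equation}\label{peaks}
\alpha_n=2^{-(\kappa_*+o(1))s_n},\qquad h_{s_n+i}\leq\alpha_n2^{\eta|i|-\kappa_*i}.
\end{equation}
Let $v$ be the limit of $U_{s_n}/\alpha_n$ given by Lemma~\ref{L:limit}. We will show that $v=0$.

Choose $\kappa<\kappa_*$ with $p\kappa>\kappa_*$. By Proposition~\ref{P:rapid}(ii) and $p\leq2$,
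\begin{equation}\label{source}
\|F(U_{s_n})\|_{L^1(10\leq t\leq20,\ r\leq2)}\lesssim2^{-p\kappa s_n}=o(\alpha_n).
\end{equation}
Given a spherical harmonic $Y$ of degree $k$ and $f\in C_c^\infty((13,17))$, set
\[
\varphi(t,x)=r^kY(x/r)\int_{S^{N+2k-1}}f(t-r\omega_1)\,d\omega,
\]
where $d\omega$ is the normalized measure. This is a smooth free wave on $\R^{1+N}$, and $\theta(r)\varphi$ is supported in the region appearing in \eqref{source}. We test the equation for $U_{s_n}$ with $\theta(r)\varphi$, divide by $\alpha_n$, and pass to the limit. The result is
\[
\int v\,\Box\bigl(\theta(r)\varphi\bigr)\,dz=0.
\]

By Lemma~\ref{L:liouville}, $v_Y=\sum_i\mu_i\Psi_i$ for finitely many constants $\mu_i$. Near the axis, therefore, $v_Y=r^{2-N-k}(\sum_i\mu_it^i+O(r^2))$. Green's formula on $\{r>\eps\}$, with $\eps\to0$, turns the last identity into
\[
(N-2+2k)\int f(t)\sum_i\mu_it^i\,dt=0.
\]
Since $f$ is arbitrary, all $\mu_i$ vanish. Thus $v=0$.

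By \eqref{peaks} and Proposition~\ref{P:axis}, $U_{s_n}/\alpha_n$ is bounded in $H^1_{\rm loc}(\{r>0\})$. It therefore tends to zero strongly in $L^2_{\rm loc}(\{r>0\})$. Now apply Corollary~\ref{C:cacc} with $j=s_n$, and let $J\to\infty$. For each fixed $i\geq-C$, the scale $2^{s_n+i}$ contributes $o(\alpha_n^2)$ to the right side. This contribution is also bounded by a multiple of
\[
\tilde c_{s_n+i}^2\lesssim2^{-2(\kappa_*-\eta)i}\alpha_n^2,
\]
which is summable in $i$. We conclude that $\alpha_n^2=h_{s_n}^2=o(\alpha_n^2)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Theorems~\ref{T:res} and~\ref{T:slow} give $\kappa_*>\frac12$. By Proposition~\ref{P:rapid}(i), $u=Q(x)$ in the frame introduced after Corollary~\ref{C:line}. Restricting to a laboratory slice shows that $Q\in\dot H^1\setminus\{0\}$, and \eqref{nlw} gives $-\Delta Q=F(Q)$. In the laboratory frame, $u$ is therefore a solitary wave of velocity $\ell=P/E$.
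\end{proof}

\end{document}
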